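\documentclass[a4paper,11pt]{article}
\usepackage{geometry}
\usepackage{amsthm,amsmath,amssymb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hit}{Hit}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\val}{val}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Rmk}[Thm]{Remark}

\begin{document}
\title{Langlands Duality and Length Spectra of Hitchin Representations\\ via Total Positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S$ be a closed hyperbolic surface, $G$ a split real simple Lie group, and $G^\vee$ its Langlands dual. We show that for every Hitchin representation of $\pi_1(S)$ into $G$ there is a Hitchin representation into $G^\vee$ with the same Weyl chamber valued length spectrum, up to an error bounded by a constant times hyperbolic length. The constant is independent of the representation. Consequently the boundary of the Hitchin component in Parreau's compactification depends only on the Weyl group. In particular $\PSp(2n,\R)$ and $\SO(n,n+1)$ have the same boundary, and in types $B_2$, $G_2$ and $F_4$ the boundary has an involution which exchanges long and short roots.

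The proof rests on a subtraction-free formula which approximates the length spectrum uniformly on the whole Hitchin component, including the region where curves are pinched.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $S$ be a closed oriented hyperbolic surface with fundamental group $\Gamma$, and let $G$ be a split real simple Lie group. Hitchin \cite{Hit} found a component $\Hit(G)$ of the character variety of $\Gamma$ which generalizes Teichm\"uller space. A representation $\rho\in\Hit(G)$ has a \emph{length spectrum}
\[
  \lambda\circ\rho\colon \Gamma\to\fa^+,
\]
where $\lambda$ is the Jordan projection to the closed Weyl chamber. Parreau \cite{Par} compactified $\Hit(G)$ by adding the projective limits of length spectra. We denote the resulting boundary by $\partial\Hit(G)$. For $\PSL_2(\R)$ it is Thurston's sphere of measured laminations.

The space of functions which contains $\partial\Hit(G)$ is built from the Weyl chamber alone. Two split groups with the same Weyl group therefore give two subsets of one space, and one may ask whether they are equal. This is a question about the Langlands dual pair $G$, $G^\vee$. It has content in types $B_n$ and $C_n$, and also in types $G_2$ and $F_4$, where duality reverses the Dynkin diagram.

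There is evidence on both sides. Before passing to the limit, the length spectrum of a Zariski dense representation does distinguish $B_n$ from $C_n$, by a theorem of Benoist \cite{Ben}. In the limit one obtains actions on Euclidean buildings, and the buildings of the two groups are not isomorphic. On the other hand, Kapovich, Leeb and Millson \cite{KLM} proved that the possible side lengths of a polygon in a thick Euclidean building depend only on the Weyl group.

In this paper we answer the question. Let $\psi\colon\fa\to\fa^\vee$ be the identification of Cartan subspaces given by an invariant scalar product, and let $\ell$ denote hyperbolic length on $S$. We construct, for each $\rho\in\Hit(G)$, a representation $\rho^\vee\in\Hit(G^\vee)$ such that
\[
  \big\|\lambda(\rho^\vee(\gamma))-\psi\lambda(\rho(\gamma))\big\|\leqslant C\,\ell(\gamma)\qquad\text{for all }\gamma\in\Gamma,
\]
where $C$ is independent of $\rho$ and $\gamma$ (Theorem \ref{main}). It follows that
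\[
  \psi\big(\partial\Hit(G)\big)=\partial\Hit(G^\vee).
\]
For example, the $n$ largest eigenvalues of a Hitchin representation into $\PSp(2n,\R)$ agree, up to factors $e^{\pm C\ell(\gamma)}$, with those of a Hitchin representation into $\SO(n,n+1)$. Over a non-archimedean real closed field the error disappears, and the two groups have exactly the same length spectra (Corollary \ref{nonarch}).

Two tools go into the proof. The first is the comparison map which raises each factorization parameter of a totally positive element to a power prescribed by the symmetrizer of the Cartan matrix. It originates in work of Kashiwara \cite{Kas} on crystals and of Fock and Goncharov \cite{FG2} on cluster varieties. Alekseev, Berenstein, Hoffman and Li \cite{ABHL} showed that it is tropically compatible with changes of factorization and with the twist map. We extend this compatibility to eigenvalues. For a surface with punctures this is enough, since holonomies are then finite totally positive words \cite{FG}.

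The second tool deals with closed surfaces. Here the coordinates of Fock and Goncharov \cite{FG} and of Bonahon and Dreyer \cite{BD} express the holonomy across a closed leaf as an infinite product. The product converges slowly when some simple root lengths of the leaf are small, and then it cannot be compared with its dual term by term. We show that this slow convergence has the same effect on the length spectrum as a change of the twist parameter (Proposition \ref{finite}). So every Hitchin representation is uniformly approximated by finite words.

Tropical coordinates and buildings have been used to study degenerations of positive representations by Fock and Goncharov \cite{FG}, Le \cite{Le} and Martone \cite{Mar}. Burger, Iozzi, Parreau and Pozzetti \cite{BIPP} realize boundary points by representations over real closed fields. For closed surfaces, boundaries have been related to flat structures and geodesic currents by Ouyang and Tamburelli \cite{OT} and by Reid \cite{Reid}. As far as we know, the boundaries for Langlands dual groups have not been compared before, and their equality has not been stated as a conjecture. Our theorem compares the two boundaries; it does not give a geometric description of their points.

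Section \ref{sec:back} collects the facts we need on total positivity and Hitchin representations. Section \ref{sec:words} compares Jordan projections of positive words in $G$ and $G^\vee$. In Section \ref{sec:data} we describe Hitchin representations by gluing data, and in Section \ref{sec:finite} we remove the infinite products from this description. The main theorem and its consequences are proved in Section \ref{sec:main}. Appendix \ref{app} writes out $\psi$ in types $B_n$ and $C_n$.

\section{Background on Total Positivity and Hitchin Representations}\label{sec:back}

\subsection{Split Groups}

Let $G$ be the group of real points of a split simple group of adjoint type. A simply laced group is its own dual, with $\psi$ the identity, so we assume that $G$ has type $B_n$, $C_n$, $F_4$ or $G_2$. Then the longest element of the Weyl group is $w_0=-1$.

Fix opposite Borel subgroups $B,B^-$ with unipotent radicals $U,U^-$, and Chevalley generators $e_i,f_i$. Put $x_i(a)=\exp(ae_i)$ and $y_i(a)=\exp(af_i)$. The simple roots $\alpha_i$ identify $B\cap B^-$ with $(\R^\times)^r$. Let $A=\exp\fa$ be its identity component. Let $\overline{s}_i$ be the image of $\left[\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right]$ under the $i$-th homomorphism $\SL_2\to G$. For $h\in A$, $a,b>0$ and $i\neq j$ we have
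\begin{gather}
 hx_i(a)=x_i(h^{\alpha_i}a)h,\qquad hy_i(a)=y_i(h^{-\alpha_i}a)h,\qquad x_i(a)y_j(b)=y_j(b)x_i(a),\label{rel1}\\
 x_i(a)y_i(b)=y_i\Big(\frac{b}{1+ab}\Big)\,\alpha_i^\vee(1+ab)\,x_i\Big(\frac{a}{1+ab}\Big),\label{rel2}\\
 x_i(a)\overline{s}_i=y_i(a^{-1})\,\alpha_i^\vee(a)\,x_i(-a^{-1}).\label{rel3}
\end{gather}

Fix a reduced word $\mathbf{i}=(i_1,\dots,i_\nu)$ for $w_0$, and put $\sigma=\overline{s}_{i_\nu}\cdots\overline{s}_{i_1}$. Conjugation by $\sigma$ exchanges $x_i(a)$ and $y_i(-a)$ and inverts $A$. In particular $\sigma^2=1$. The antiautomorphism
\[
  g\mapsto g^*:=\sigma g^{-1}\sigma
\]
exchanges $x_i(a)$ and $y_i(a)$, and fixes $A$ pointwise.

Let $\chi_i\colon U\to\R$ be the homomorphism with $\chi_i(x_j(a))=\delta_{ij}a$. We extend it to $AU$ by $\chi_i(hu)=\chi_i(u)$. Then
\begin{equation}\label{cocycle}
  \chi_i(g\cdot hu)=h^{-\alpha_i}\chi_i(g)+\chi_i(u)\qquad (g\in AU,\ h\in A,\ u\in U).
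\end{equation}

\subsection{Total Positivity}

We use the following results of Lusztig \cite{Lus}. The monoid $U_{\geqslant0}$ generated by the $x_i(a)$ with $a>0$ is closed, and each of its elements is a product of at most $\nu$ generators. The products $x_{i_1}(a_1)\cdots x_{i_\nu}(a_\nu)$ with all $a_k>0$ parametrize a subsemigroup $U_{>0}$, which does not depend on the reduced word. Put $U^-_{\geqslant 0}=U_{\geqslant 0}^*$, $U^-_{>0}=U_{>0}^*$ and $B_{>0}=U_{>0}A$. In the flag variety, where $B^-=\sigma B$, one has
\begin{equation}\label{posflags}
  U_{>0}\cdot B^-=U^-_{>0}\cdot B.
\end{equation}
Let $G_{\geqslant0}$ be the monoid generated by $U_{\geqslant0}$, $U^-_{\geqslant 0}$ and $A$. By \eqref{rel1} and \eqref{rel2} it equals $U^-_{\geqslant0}AU_{\geqslant0}$. We write $[g]_0\in A$ for the middle factor of $g$.

For each $i$ there is a $G$-module $V_i$, with a basis of weight vectors, which has these properties.
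\begin{enumerate}
\item[(V1)] All $e_j$ and $f_j$ act by matrices with nonnegative entries.
\item[(V2)] One basis vector $v_+$ has weight $m_i\omega_i$, a positive integer multiple of the $i$-th fundamental weight. All other basis vectors have lower weights.
\item[(V3)] The directed graph of nonzero entries of $\sum_j(e_j+f_j)$ is strongly connected.
\end{enumerate}
To obtain it, realize $G$ as the fixed subgroup of a diagram automorphism of a simply laced adjoint group. Then $e_j$ and $f_j$ are sums of Chevalley generators over an orbit of nodes. Take an irreducible module of the larger group whose highest weight is a multiple of a fundamental weight in the orbit $i$, with its canonical basis. Property (V1) is Lusztig's positivity theorem \cite[Section 3]{Lus}. Property (V3) follows from irreducibility under the larger group.

The spectral radius of $g\in G$ on $V_i$ is $\exp\langle m_i\omega_i,\lambda(g)\rangle$. For $g\in G_{\geqslant0}$, the diagonal entry at $v_+$ is $g_{++}=[g]_0^{m_i\omega_i}$.

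Along with $V_i$ we consider the module in which $g$ acts by the transposed matrix of $g^*$. It also satisfies (V1). \emph{All inequalities between elements of $G_{\geqslant 0}$ are meant entry by entry, in these $2r$ modules.} They are preserved by products and by $g\mapsto g^*$. We write $g\asymp g'$ if $C^{-1}g\leqslant g'\leqslant Cg$ for a uniform constant $C$. Multiplying the parameter of $x_i(a)$ or $y_i(a)$ by a factor bounded away from $0$ and $\infty$ does not change it up to $\asymp$.

\subsection{Hitchin Representations}

Compose a Fuchsian representation of $\Gamma$ with a principal homomorphism $\PSL_2(\R)\to G$. The \emph{Hitchin representations} are the $G$-conjugates of the points in the same connected component of $\Hom(\Gamma,G)$. They form a union of connected components.

\begin{Thm}[Fock--Goncharov {\cite[Theorem 1.15]{FG}}; see also Labourie \cite{Lab}]\label{FGthm}
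A Hitchin representation admits a continuous equivariant map $\xi\colon\partial\mathbb{H}^2\to G/B$ with the following property. If $z_0,\dots,z_k$ are cyclically ordered, in either direction, then $(\xi(z_0),\dots,\xi(z_k))$ is a $G$-translate of
\[
  (B,\ B^-,\ u_1B^-,\ \dots,\ u_1\cdots u_{k-1}B^-)\qquad\text{with } u_1,\dots,u_{k-1}\in U_{>0}.
\]
\end{Thm}

Parreau's boundary $\partial\Hit(G)$ consists of the projective classes of the nonzero functions $\Gamma\to\fa^+$ of the form
\[
  \gamma\mapsto\lim_{k\to\infty}s_k^{-1}\lambda(\rho_k(\gamma)),
\]
where the $\rho_k$ are Hitchin representations and $s_k\to\infty$; see \cite{Par}.

\section{Positive Words}\label{sec:words}

In this section we introduce the comparison between $G$ and $G^\vee$, and show that it nearly preserves Jordan projections.

Let $a_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle$. We denote by $G^\vee$ the split adjoint group with the transposed Cartan matrix, so that $\fa^\vee=\fa^*$. Choose positive rational numbers $d_i$ with $a_{ij}d_j=a_{ji}d_i$, and define $\psi\colon\fa\to\fa^\vee$ by the first of the equations
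\begin{equation}\label{psi}
  \psi(\alpha_i^\vee)=d_i\alpha_i,\qquad \langle\psi(H),\alpha_i^\vee\rangle=d_i\langle\alpha_i,H\rangle .
\end{equation}
The second equation follows from the first. The map $\psi$ commutes with the Weyl group and identifies the two chambers. Put $\varPsi=\exp\circ\,\psi\circ\log\colon A\to A^\vee$.

\begin{Def}
A \emph{positive word} in $G$ is a finite sequence of letters $x_i(a)$, $y_i(a)$ and $h$, where $a>0$ and $h\in A$. Forgetting the parameters $a$ and $h$ gives its \emph{pattern}. A positive word in $G$ and a positive word in $G^\vee$ are \emph{$K$-close} if they have the same pattern, and corresponding parameters satisfy
\[
  |\log a^\vee-d_i\log a|\leqslant K,\qquad \|\log h^\vee-\psi\log h\|\leqslant K .
\]
We say \emph{close} if $K$ is a uniform constant.
\end{Def}

An element of $B_{>0}$ is always regarded as a word $x_{i_1}(a_1)\cdots x_{i_\nu}(a_\nu)h$. Passing to the $0$-close word is the comparison map of \cite[Section 5.3]{ABHL}. The next lemma is the part of their compatibility result that we need.

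\begin{Lem}\label{moves}
Each of the following operations, performed on two $K$-close words at the same place, gives $K'$-close words, with $K'$ depending only on $K$: applying \eqref{rel1}; applying \eqref{rel2} from left to right; multiplying two adjacent torus letters; replacing $x_i(a)$ by $y_i(a^{-1})\alpha_i^\vee(a)$.
\end{Lem}
\begin{proof}
All monomial expressions match by \eqref{psi}. The only sum is $1+ab$, and the ratio of $(1+ab)^{d_i}$ to $1+a^{d_i}b^{d_i}$ lies between $1/2$ and $2^{d_i}$.
\end{proof}

\begin{Pro}\label{jordan}
Let $w$ and $w^\vee$ be $K$-close words with $N$ letters. Assume that for each $i$ they contain letters $x_i$ and $y_i$. Then
\[
  \|\lambda(w^\vee)-\psi\lambda(w)\|\leqslant C(1+K)N,
\]
where $C$ depends only on $G$ and $\psi$.
\end{Pro}
\begin{proof}
Changing the logarithm of a parameter by at most $K$ changes the matrix entries of that letter by factors at most $e^{CK}$. The spectral radius of a nonnegative matrix is monotone in the entries. So we may assume $K=0$.

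Let $s$ be the vector of logarithms of the parameters of $w=w(s)$. In $V_i$, each nonzero entry of a letter is the exponential of a linear form in $s$, times a positive number from a fixed finite set. Replace this entry by the linear form, and replace zero entries by $-\infty$. Let $T(s)$ be the max-plus product of the resulting matrices. An entry of $w$ is a sum of at most $(\dim V_i)^N$ products of entries of letters. Hence its logarithm differs from the corresponding entry of $T(s)$ by at most $CN$.

The spectral radius of a nonnegative $n\times n$ matrix lies between $\mu$ and $n\mu$, where $\mu$ is the largest geometric mean of the entries along a cycle. Let $\kappa_i(s)$ be the largest arithmetic mean along a cycle of $T(s)$, and define $\kappa(s)\in\fa$ by $\langle m_i\omega_i,\kappa(s)\rangle=\kappa_i(s)$. We obtain
\begin{equation}\label{kappa}
  \|\lambda(w)-\kappa(s)\|\leqslant CN .
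\end{equation}

The graph of finite entries of $T(s)$ has a loop at each vertex. By (V3) and the assumption on the letters, it is strongly connected. A long closed path based at $v_+$ can therefore spend all but boundedly many steps on an optimal cycle. So $\kappa_i(s)$ is the limit of $1/k$ times the $(+,+)$ entry of the $k$-th max-plus power of $T(s)$. That entry equals $\lim_{t\to\infty}t^{-1}\log (w(ts)^k)_{++}$. Thus
\[
  \kappa(s)=\lim_{k\to\infty}\ \lim_{t\to\infty}\ \frac{1}{kt}\log\,[w(ts)^k]_0 .
\]

The same formula holds for the vector $\kappa^\vee(s)$ defined by the $0$-close words $w^\vee(ts)$. Fix $k$. A sequence of operations from Lemma \ref{moves}, independent of $t$, brings both $w(ts)^k$ and $w^\vee(ts)^k$ to the form $U^-AU$. Hence $\log[w^\vee(ts)^k]_0-\psi\log[w(ts)^k]_0$ is bounded as $t\to\infty$. It follows that $\kappa^\vee(s)=\psi\kappa(s)$. Now apply \eqref{kappa} in both groups.
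\end{proof}

\section{Hitchin Representations and Their Gluing Data}\label{sec:data}

In this section we recall the Fock--Goncharov description of Hitchin representations, in a form adapted to positive words. We begin with a single ideal triangle.

\subsection{Triangles}

The proof of part (a) of the next lemma follows the treatment of the twist map in \cite[Section 5.4]{ABHL}.

\begin{Lem}\label{twist}
Let $u\in U_{>0}$.
\begin{enumerate}
\item[(a)] There are unique $\Phi(u)\in U_{>0}$ and $t(u)\in A$ with $u\sigma\in\Phi(u)^*\,t(u)\,U$. They are continuous rational functions of the parameters of $u$, and they preserve closeness.
\item[(b)] For each $i$ we have $u\in x_i\big(1/\chi_i(\Phi(u))\big)\,U_{\geqslant0}$.
\end{enumerate}
\end{Lem}
\begin{proof}
(a) We show by descending induction on $k$ that
\[
  u\sigma\in y_{i_\nu}(\cdot)\cdots y_{i_{k+1}}(\cdot)\ h\ x_{i_1}(\cdot)\cdots x_{i_k}(\cdot)\ \overline{s}_{i_k}\cdots\overline{s}_{i_1}\,U
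\]
with positive parameters and $h\in A$. This is clear for $k=\nu$. For the induction step, apply \eqref{rel3} to $x_{i_k}(a)\overline{s}_{i_k}$. The root $s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$ is positive, so the factor $x_{i_k}(-a^{-1})$ passes to the right into $U$. Move the other two factors to the left by \eqref{rel1} and \eqref{rel2}. The case $k=0$ is the claim. Only operations from Lemma \ref{moves} were used.

(b) Use a reduced word beginning with $i$ to write $u=x_i(a)u'$, where $u'\in U_{\geqslant0}\cap B^-s_iw_0B^-$. Let $v$ be a highest vector of the $i$-th fundamental module, on which $G$ acts projectively. Since $\sigma v$ is a lowest vector, $u'\sigma v$ is a nonzero multiple of $f_iv$ plus terms of lower weight. The weight $\omega_i-2\alpha_i$ does not occur. Hence $u\sigma v$ is proportional to $v+a^{-1}f_iv+\cdots$. By (a) it is also proportional to $v+\chi_i(\Phi(u))f_iv+\cdots$.
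\end{proof}

\begin{Def}
A \emph{triangle} in $G$ is a triple $(L_1,L_2,L_3)$ of elements of $B_{>0}$, indexed modulo $3$, with $L_1\sigma L_2\sigma L_3\sigma=1$. We write $L_a=u_ah_a$ with $u_a\in U_{>0}$, and call $h_a\in A$ the \emph{Cartan parts}.
\end{Def}

The defining relation can be written as $L_a\sigma L_{a+1}=L_{a-1}^*$, which gives $u_a\sigma\in L_{a-1}^*h_ah_{a+1}^{-1}U$. Comparing with Lemma \ref{twist}(a), we find
\begin{equation}\label{triangle}
  L_{a-1}=h_{a-1}\Phi(u_a),\qquad h_{a+1}=h_{a-1}h_a\,t(u_a)^{-1}.
\end{equation}

\begin{Lem}\label{trianglelemma}
The space of triangles is homeomorphic to $Z\times A^3$, where $Z$ is connected and the second projection records the Cartan parts. Given a triangle in $G$ and elements $h_a^\vee\in A^\vee$ close to its Cartan parts, there is a close triangle in $G^\vee$ with Cartan parts $h_a^\vee$.
\end{Lem}
\begin{proof}
Choose $(u_1,h_1,h_3)\in U_{>0}\times A^2$ freely. Define $L_3$ and $h_2$ by \eqref{triangle} with $a=1$, and put $L_2=\sigma L_1^{-1}L_3^*$. Then $L_2\in Uh_2$ and the defining relation holds. The derivation of \eqref{triangle} now applies with $a=3$, and gives $L_2=h_2\Phi(u_3)\in B_{>0}$. So triangles are parametrized by the connected space $U_{>0}\times A^2$. By Lemma \ref{twist}(a), close parameters give close triangles.

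The group $A^3$ acts on triangles by $L_a\mapsto k_aL_ak_{a+1}$. This replaces $h_a$ by $h_ak_ak_{a+1}$. Since $A$ is a real vector group, the action on Cartan parts is simply transitive. This gives the product decomposition. It also shows that a bounded change of Cartan parts is effected by a bounded element of $A^3$, which preserves closeness.
\end{proof}

\subsection{Gluing Data}

Fix a simple closed geodesic $c\subset S$. Complete it to a maximal geodesic lamination by finitely many \emph{open leaves} which spiral to $c$. We choose the directions of spiraling as follows: approaching a lift of $c$ in $\mathbb{H}^2$ from either side, one eventually crosses leaves which share their \emph{left} endpoint with that lift. The open leaves with a given endpoint form a \emph{fan}, which is invariant under a conjugate of $c$. From now on constants may depend on these choices, on $S$, $G$ and $\psi$, and on nothing else.

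A path which crosses a complementary ideal triangle makes a \emph{left} or a \emph{right turn}, according to the side on which it passes the vertex common to its entrance and its exit. Number the sides of each ideal triangle so that a left turn leads from side $a$ to side $a+1$.

Suppose that a triangle in $G$ is assigned to each ideal triangle of $S$. We attach $L_a$ to the left turn from side $a$ to side $a+1$, and $L_a^*$ to the reverse path, which is a right turn. The left turns form two cycles, one on each side of $c$. Choose a base leaf in each cycle, and let
\[
  b=nh,\qquad b'=n'h'\qquad (n,n'\in U_{>0},\ h,h'\in A)
\]
be the products of the left turns along the two cycles.

\begin{Def}
A \emph{gluing datum} $(\mathbf{L},\tau)$ consists of an element $\tau\in A$ and an assignment $\mathbf{L}$ of triangles for which $h=h'$ and $h^{\alpha_i}<1$ for all $i$.
\end{Def}

For a gluing datum put
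\[
  u_{(k)}=b^kh^{-k}=n\,(hnh^{-1})\cdots(h^{k-1}nh^{1-k}),\qquad u=\lim_{k\to\infty}u_{(k)} .
\]
The limit exists, since conjugation by $h$ contracts $U$. It is the only element of $U$ with $b=uhu^{-1}$. Define $u'_{(k)}$ and $u'$ from $b'$ in the same way, and put
\[
  X_j=u\,\tau h^j\,u'^*,\qquad j\in\mathbb{Z}.
\]
Then $bX_j=X_{j+1}=X_jb'^*$.

Attach $X_0$ to a fixed path which crosses $c$ from the first base leaf to the second, and attach $\sigma$ to the reversal of the coorientation of a leaf. By van Kampen's theorem, the relations $\sigma^2=1$, $L_1\sigma L_2\sigma L_3\sigma=1$ and $bX_0=X_0b'^*$ show that these elements are the transition functions of a flat $G$-bundle on $S$. Its holonomy $\rho_{\mathbf{L},\tau}\colon\Gamma\to G$, based at a fixed cooriented leaf, depends continuously on the datum.

\begin{Pro}[{cf. \cite[Section 7]{FG}}]\label{param}
The Hitchin representations are exactly the conjugates of the representations $\rho_{\mathbf{L},\tau}$.
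\end{Pro}
\begin{proof}
Let $\rho$ be Hitchin, and let $\xi$ be as in Theorem \ref{FGthm}. Consider a cooriented geodesic with left endpoint $p$ and right endpoint $q$. Call $g\in G$ a \emph{frame} for it if
\[
  \xi(p)=gB,\qquad \xi(q)=gB^-,\qquad \xi(z)\in gU_{>0}B^-\ \text{ for all $z$ in front of the geodesic}.
\]
If $k\in B\cap B^-$ and $kU_{>0}k^{-1}$ meets $U_{\geqslant0}$, then $k\in A$, as one sees from the signs of the $\chi_i$. Together with Theorem \ref{FGthm} for triples and quadruples, this gives three facts. First, frames exist and are unique up to right multiplication by $A$. Second, if $\xi(z)=gwB^-$ with $w\in U_{>0}$, then $gw$ is a frame for the geodesic $(p,z)$. Third, $\xi(z)\in gU_{>0}^{-1}B^-=g\sigma U^-_{>0}B$ for $z$ behind the geodesic. By \eqref{posflags}, the third fact says that $g\sigma$ is a frame for the opposite coorientation.

Choose frames equivariantly on the lifts of the open leaves, with opposite coorientations related by $\sigma$. If $g_1,g_2,g_3$ are the inward frames of an ideal triangle, then the elements $L_a=g_a^{-1}g_{a+1}\sigma$ form a triangle in $G$.

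Let $g$ be the frame of a lift of the first base leaf, cooriented towards the corresponding lift $\tilde c$ of $c$. The $gu_{(k)}$ are frames for leaves which converge to $\tilde c$. The flags at the ends of $\tilde c$ are opposite and $\xi$ is continuous, so the sequence $u_{(k)}$ converges. Since $\chi_i(u_{(k)})=\chi_i(n)\sum_{l<k}h^{l\alpha_i}$, we get $h^{\alpha_i}<1$. Flags in front of $\tilde c$ lie in $guU_{\geqslant0}B^-$, so $gu$ is a frame for $\tilde c$.

The other side gives a frame $g'u'$ for the opposite coorientation. Hence $g'u'\sigma=gu\tau$ for some $\tau\in A$; that is, $g^{-1}g'\sigma=u\tau u'^*$. A generator of the stabilizer of $\tilde c$ acts as $h$ in the frame $gu$, and its inverse acts as $h'$ in the frame $g'u'$. Therefore $h=h'$, and $\rho$ is conjugate to $\rho_{\mathbf{L},\tau}$.

Conversely, the conditions on a gluing datum are convex in the logarithms of the Cartan parts. By Lemma \ref{trianglelemma}, the space of gluing data is connected. Some of its points give Hitchin representations, so all of them do.
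\end{proof}

\subsection{Holonomy along a Closed Geodesic}

Let $\gamma\in\Gamma$ be an element which is not conjugate to a power of $c$. Its axis is transverse to the lamination. Each crossing of a lift of $c$ is preceded by an infinite run of left turns and followed by an infinite run of right turns. The first run has a first turn, because the leaves of a fan shrink to a point of $\partial\mathbb{H}^2$ in the backward direction. Likewise the second run has a last turn.

Cut both runs at the lifts of the base leaves. This expresses the conjugacy class of $\rho_{\mathbf{L},\tau}(\gamma)$ as a finite cyclic product $W_\gamma$ of left turns, right turns and factors $X_j$. The form of this product depends only on $\gamma$, and it contains turns of both kinds. We choose the cuts so that each $X_j$ occurs in a context
\begin{equation}\label{context}
  \cdots R\cdot P\,X_j\,P'^*\cdot R'^*\cdots .
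\end{equation}
Here $P$ and $P'$ are nonempty terminal segments of the products of turns $b$ and $b'$, and $R$ and $R'$ are right turns. The outer factors $R$ and $R'^*$ may belong to neighboring blocks of the form $PX_jP'^*$.

Let $N(\gamma)$ be the number of factors of $W_\gamma$ plus the sum of the numbers $|j|$.

\begin{Lem}\label{length}
We have $N(\gamma)\leqslant C\ell(\gamma)$.
\end{Lem}
\begin{proof}
Mark a point on each open leaf of $S$, and lift the marks to $\mathbb{H}^2$. Call an open leaf crossed by the axis a \emph{bend} if the turns before and after it are of different kinds. The two triangles adjacent to a bend form an ideal quadrilateral, and the axis joins two opposite sides of it. There are finitely many such quadrilaterals up to $\Gamma$. So the part of the axis in the quadrilateral has length bounded below, and it passes within bounded distance of the mark.

Each triangle along the axis lies in at most two of these quadrilaterals. Hence, over one period, both the number of bends and the sum of the distances between the marks of consecutive bends are at most $C\ell(\gamma)$.

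Two consecutive bends either lie in one fan, $k$ turns apart, or are separated by one block $PX_jP'^*$. Fans are periodic under a translation of length $\ell(c)$. So the distance between the two marks is at least $k/C-C$ in the first case, and at least $|j|/C-C$ in the second. Summing over the bends proves the lemma.
\end{proof}

\section{Pinching and Twisting}\label{sec:finite}

The factors $X_j$ contain the infinite products $u$ and $u'$, which blow up as $h^{\alpha_i}\to1$. In this section we replace them by products of fixed length, at the price of changing $\tau$.

Fix a positive integer $D$ which bounds the height of the difference of any two weights of any $V_i$, for both $G$ and $G^\vee$. Given a gluing datum, let
\[
  \Theta=\{i\mid h^{\alpha_i}>1/2\}.
\]
Let $n_\Theta$ be obtained from the word $n$ by deleting the letters $x_i$ with $i\notin\Theta$. Put $u_\Theta=\prod_{k\geqslant0}h^kn_\Theta h^{-k}$, and define $u'_\Theta$ similarly. These elements lie in $U_{\geqslant0}$, and $\chi_i$ vanishes on them for $i\notin\Theta$. Hence they are finite products of letters with indices in $\Theta$. By \eqref{rel1} and \eqref{rel2},
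\begin{equation}\label{hattau}
  u_\Theta\,\tau\,u_\Theta'^*=v\,\widehat\tau\,v'^*,\qquad v,v'\in U^-_{\geqslant0},\quad \widehat\tau\in A,
\end{equation}
where each of $v$ and $v'$ is a product of at most $\nu$ letters $y_i(a)$ with $i\in\Theta$. If $\Theta$ is empty, then $\widehat\tau=\tau$.

\begin{Ex}
Consider the same construction in $\SL_2$, with $n=n'=x(1)$, $\tau=\diag(s,s^{-1})$ and $h^\alpha=1-1/M$, where $M>2$. Then $u=u'=x(M)$, and
\[
  u\tau u'^*=\begin{bmatrix}s+M^2/s& M/s\\ M/s&1/s\end{bmatrix},\qquad \widehat\tau=\diag(\widehat s,\widehat s^{\,-1}),\quad \widehat s=s+M^2/s .
\]
The bound $\widehat s\geqslant 2M$ reflects the wide collar around a short geodesic. So $\widehat\tau$ records the collar and the twist together.
\end{Ex}

Let $\widehat W_\gamma$ be the positive word obtained from $W_\gamma$ by replacing each $X_j$ with
\[
  u_{(D)}\,\widehat\tau h^j\,u'^*_{(D)}=b^D\,\widehat\tau\,h^{j-2D}\,(b'^*)^D .
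\]
We write the power of $h$ as $|j-2D|$ letters $h^{\pm1}$. The pattern of $\widehat W_\gamma$ depends only on $\gamma$, and it has at most $CN(\gamma)$ letters.

\begin{Pro}\label{finite}
For every gluing datum and every $\gamma$ not conjugate to a power of $c$,
\[
  \big\|\lambda(\rho_{\mathbf{L},\tau}(\gamma))-\lambda(\widehat W_\gamma)\big\|\leqslant CN(\gamma).
\]
\end{Pro}

We prepare the proof with three lemmas. The first isolates the slowly converging part of $u$.

\begin{Lem}\label{split}
We have $u\asymp u_{(D)}u_\Theta$.
\end{Lem}
\begin{proof}
Work in one of our modules, and write $n=1+\sum_{\beta>0}n_\beta$, where the nonnegative matrix $n_\beta$ raises weights by $\beta$. Then $n_\Theta$ is obtained by keeping only those $\beta$ which are supported on $\Theta$. For such $\beta$ we have $2^{-D}\leqslant h^\beta\leqslant 1$ whenever $\beta$ is a difference of weights. Hence
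\[
  u=u_{(D)}\,h^Duh^{-D}\geqslant u_{(D)}\,h^Du_\Theta h^{-D}\geqslant 2^{-D^2}u_{(D)}u_\Theta .
\]

For the opposite inequality, expand the infinite product as
\[
  u=\sum_{p\leqslant D}\ \sum_{\beta_1,\dots,\beta_p}E(\beta_1,\dots,\beta_p)\,n_{\beta_1}\cdots n_{\beta_p},
\]
where
\[
  E(\beta_1,\dots,\beta_p)=\sum_{0\leqslant k_1<\dots<k_p}\ \prod_{s=1}^p h^{k_s\beta_s}=\prod_{s=1}^p\frac{h^{(s-1)\beta_s}}{1-h^{\beta_s+\dots+\beta_p}} .
\]
Let $q$ be the last index for which $\beta_q$ is not supported on $\Theta$, and put $q=0$ if there is none. The denominators with $s\leqslant q$ are at least $1/2$. Therefore
\[
  E(\beta_1,\dots,\beta_p)\leqslant 2^D\Big(\prod_{s\leqslant q}h^{(s-1)\beta_s}\Big)E(\beta_{q+1},\dots,\beta_p).
\]
The product in parentheses is at most the coefficient of $n_{\beta_1}\cdots n_{\beta_q}$ in the expansion of $u_{(D)}$. The last factor is the coefficient of $n_{\beta_{q+1}}\cdots n_{\beta_p}$ in the expansion of $u_\Theta$. Summing, we get $u\leqslant 2^Du_{(D)}u_\Theta$.
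\end{proof}

The second lemma shows that $v$ stays small, however large $u_\Theta$ is.

\begin{Lem}\label{small}
Every letter $y_i(a)$ of $v$ satisfies $a\,\chi_i(n)\leqslant 2^D$.
\end{Lem}
\begin{proof}
Let $i\in\Theta$. We have $n_\Theta\geqslant\chi_i(n)e_i$ as matrices, so
\[
  u_\Theta=n_\Theta\cdot hu_\Theta h^{-1}\geqslant 2^{-D}\chi_i(n)\,e_iu_\Theta .
\]
Multiply on the right by $\tau u_\Theta'^*$. Writing $g$ for the element \eqref{hattau}, we obtain $\chi_i(n)\,e_ig\leqslant 2^Dg$. In $V_i$ we have $gv_+=g_{++}\,(v_++\chi_i(v^*)f_iv_++\cdots)$, and so $(e_ig)_{++}=m_i\chi_i(v^*)\,g_{++}$. It follows that $\chi_i(v^*)\chi_i(n)\leqslant2^D$. Finally, $a\leqslant\chi_i(v^*)$.
\end{proof}

The third lemma shows that such letters are absorbed at the place where the geodesic enters the fan.

\begin{Lem}\label{absorb}
In the context \eqref{context}, we have $RPu_{(D)}\,v\asymp RPu_{(D)}$.
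\end{Lem}
\begin{proof}
Since $v$ has at most $\nu$ letters, it suffices to treat one letter $y_i(a)$, with $i\in\Theta$ and $a\chi_i(n)\leqslant2^D$.

Write $R=L_e^*$. This turn leaves its triangle through side $e$. The left turn $L=L_{e-1}$ leaves through the same side, so it is the turn preceding $P$ in the fan. Thus $LP$ is a terminal segment of $b^2$. By \eqref{triangle} we have $\chi_i(L)=\chi_i(\Phi(u_e))$. Lemma \ref{twist}(b) then gives $R\in G_{\geqslant0}\,y_i(1/\chi_i(L))$. Consequently
\begin{equation}\label{Rabs}
  R\,y_i(a')\asymp R\qquad\text{whenever $a'\geqslant 0$ and $a'\chi_i(L)$ is bounded.}
\end{equation}

Write $Pu_{(D)}=kw$, where $k\in A$ and $w\in U_{\geqslant0}$. By \eqref{cocycle}, multiplication on the left by an element of $B_{>0}$ increases $\chi_i$. Hence
\[
  k^{-\alpha_i}\chi_i(L)+\chi_i(w)=\chi_i(LPu_{(D)})\leqslant\chi_i(b^2u_{(D)})=\chi_i(n)\sum_{l=-2}^{D-1}h^{l\alpha_i}\leqslant(D+6)\chi_i(n).
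\]
So both $a\chi_i(w)$ and $k^{-\alpha_i}a\chi_i(L)$ are bounded. By the first bound and \eqref{rel2}, the letter $y_i(a)$ commutes with each of the at most $\nu$ letters of $w$ up to $\asymp$. By the second bound and \eqref{Rabs},
\[
  R\,kw\,y_i(a)\asymp R\,k\,y_i(a)\,w=R\,y_i(k^{-\alpha_i}a)\,kw\asymp R\,kw. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{finite}]
The three lemmas hold equally on the other side of $c$, and we may apply $*$ to their conclusions. Lemma \ref{split} gives
\[
  X_j\asymp u_{(D)}\cdot u_\Theta\,\tau h^j\,u_\Theta'^*\cdot u'^*_{(D)} .
\]
Conjugation by $h^{\pm j}$ changes the entries of $u_\Theta$ and of $v$ by factors at most $2^{D|j|}$. Up to such factors we may therefore make the replacements
\[
  u_\Theta\,\tau h^j\,u_\Theta'^*\ \rightsquigarrow\ h^j\,u_\Theta\tau u_\Theta'^*=h^j\,v\widehat\tau v'^*\ \rightsquigarrow\ v\,\widehat\tau h^j\,v'^* .
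\]
Do this for every factor $X_j$ of $W_\gamma$. Then delete the factors $v$ and $v'^*$, one at a time, by Lemma \ref{absorb}. A deletion leaves all other factors unchanged, so it does not matter that the contexts \eqref{context} may overlap. The result is $\widehat W_\gamma$.

The spectral radius is invariant under cyclic permutation of the factors, and monotone in their entries. In each $V_i$, the steps associated with one factor $X_j$ change its logarithm by at most $C(1+|j|)$. These errors add up to at most $CN(\gamma)$.
\end{proof}

\section{Langlands Duality for Hitchin Representations}\label{sec:main}

\subsection{Comparison of Length Spectra}

We can now prove the main result.

\begin{Thm}\label{main}
There is a constant $C=C(S,G,\psi)$ with the following property. For every Hitchin representation $\rho\colon\Gamma\to G$ there is a Hitchin representation $\rho^\vee\colon\Gamma\to G^\vee$ such that
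\[
  \big\|\lambda(\rho^\vee(\gamma))-\psi\lambda(\rho(\gamma))\big\|\leqslant C\,\ell(\gamma)\qquad\text{for all }\gamma\in\Gamma .
\]
\end{Thm}
\begin{proof}
By Proposition \ref{param} we may assume $\rho=\rho_{\mathbf{L},\tau}$. Let $k\in A^\vee$ be the element on which all simple roots of $G^\vee$ take the value $1/2$. We prescribe Cartan parts in $G^\vee$ as follows: apply $\varPsi$ to all Cartan parts of $\mathbf{L}$, and then multiply one Cartan part in each of the two cycles by $k$.

By Lemma \ref{trianglelemma}, there is an assignment $\mathbf{L}^\vee$ of triangles in $G^\vee$ which has these Cartan parts and is close to $\mathbf{L}$. The products along its two cycles have the same Cartan part $h^\vee=\varPsi(h)k$. By \eqref{psi}, all simple roots are less than $1/2$ on $h^\vee$. Put
\[
  \tau^\vee=\varPsi(\widehat\tau),
\]
with $\widehat\tau$ as in \eqref{hattau}. Then $(\mathbf{L}^\vee,\tau^\vee)$ is a gluing datum. Its holonomy $\rho^\vee$ is Hitchin by Proposition \ref{param}.

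If $\gamma$ is conjugate to $c^m$, the two Jordan projections are $-|m|\log h$ and $-|m|\log h^\vee$, and the estimate is clear.

Let $\gamma$ be any other element. The set $\Theta$ of the dual datum is empty, so its modified twist is $\tau^\vee$ itself. Hence the words $\widehat W_\gamma$ and $\widehat W_\gamma^\vee$ of the two data are close, letter by letter. They have at most $CN(\gamma)$ letters. They contain turns of both kinds, and therefore all letters $x_i$ and $y_i$. Proposition \ref{jordan} gives
\[
  \|\lambda(\widehat W^\vee_\gamma)-\psi\lambda(\widehat W_\gamma)\|\leqslant CN(\gamma).
\]
It remains to apply Proposition \ref{finite} in both groups, and then Lemma \ref{length}.
\end{proof}

\begin{Rmk}
The representation $\rho^\vee$ depends on the choice of lamination, and one cannot expect an exact equality of length spectra. Indeed, let $G$ have type $C_n$ with $n\geqslant3$, and let $\rho$ and $\rho^\vee$ be any Zariski dense representations into $G$ and $G^\vee$. The two groups are simple and not isomorphic, so $(\rho,\rho^\vee)$ is Zariski dense in $G\times G^\vee$ by Goursat's lemma. By \cite{Ben}, the Jordan projections of a Zariski dense subgroup span the Cartan subspace. Hence they do not all lie on the graph of $\psi$.
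\end{Rmk}

\subsection{Comparison of Boundaries}

\begin{Thm}\label{boundary}
Composition with $\psi$ is a homeomorphism $\partial\Hit(G)\to\partial\Hit(G^\vee)$, and it commutes with the mapping class group of $S$.
\end{Thm}
\begin{proof}
Suppose that $s_k^{-1}\lambda\circ\rho_k$ converges pointwise to a nonzero function $F$, where $s_k\to\infty$. By Theorem \ref{main}, the functions $s_k^{-1}\lambda\circ\rho_k^\vee$ converge to $\psi\circ F$. So $\psi$ maps $\partial\Hit(G)$ into $\partial\Hit(G^\vee)$. The reverse inclusion follows from Theorem \ref{main} for $G^\vee$ and the numbers $d_i^{-1}$, which define $\psi^{-1}$. Both maps are continuous. They act on the values of a function, while mapping classes act on its argument, so they are equivariant.
\end{proof}

In types $B_2$, $G_2$ and $F_4$, reversing the Dynkin diagram identifies $G^\vee$ with $G$. A multiple of $\psi$ then becomes the isometric involution $\iota$ of $\fa$ which preserves $\fa^+$ and exchanges its long and short walls. This is the symmetry underlying the Suzuki and Ree groups. It is not induced by an automorphism of $G$.

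\begin{Cor}
In types $B_2$, $G_2$ and $F_4$, composition with $\iota$ is a nontrivial involution of $\partial\Hit(G)$ which commutes with the mapping class group.
\end{Cor}
\begin{proof}
Only nontriviality needs proof. Limits of Fuchsian representations take their values in the ray on which all simple roots are equal. The $d_i$ are not all equal, so by \eqref{psi} the map $\iota$ moves this ray.
\end{proof}

Finally, let $\mathbb{F}\supset\R$ be a real closed field, with a valuation $\val\colon\mathbb{F}^\times\to\R$ which is trivial on $\R$ and nonincreasing on positive elements. The Hitchin representations form a semialgebraic set. Following \cite{BIPP}, we call its $\mathbb{F}$-points \emph{Hitchin representations over $\mathbb{F}$}. The map $\exp\circ\,\lambda\colon G\to A$ is semialgebraic, so it extends to $\mathbb{F}$. Applying $-\val$ to its values gives $\lambda_{\mathbb{F}}\colon G(\mathbb{F})\to\fa^+$. This is the translation vector on the Euclidean building of $G(\mathbb{F})$.

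\begin{Cor}\label{nonarch}
For every Hitchin representation $\rho\colon\Gamma\to G(\mathbb{F})$ there is a Hitchin representation $\rho^\vee\colon\Gamma\to G^\vee(\mathbb{F})$ with
\[
  \lambda_{\mathbb{F}}(\rho^\vee(\gamma))=\psi\lambda_{\mathbb{F}}(\rho(\gamma))\qquad\text{for all }\gamma\in\Gamma.
\]
\end{Cor}
\begin{proof}
The elements $u$ and $u_\Theta$ are the unique solutions in $U$ of $u=n\,huh^{-1}$ and $u_\Theta=n_\Theta\,hu_\Theta h^{-1}$, and the $d_i$ are rational. So the space of gluing data, the holonomy map, and the map $(\mathbf{L},\tau)\mapsto(\mathbf{L}^\vee,\tau^\vee)$ are all semialgebraic. Here we start from the $0$-close parameters in the proof of Lemma \ref{trianglelemma}.

By the Tarski--Seidenberg principle, Proposition \ref{param} holds over $\mathbb{F}$. Choose a datum for $\rho$, and let $\rho^\vee$ be the holonomy of the dual datum. For fixed $\gamma$, the estimate of Theorem \ref{main} says that $\exp\lambda(\rho^\vee(\gamma))\cdot\varPsi(\exp\lambda(\rho(\gamma)))^{-1}$ has coordinates between two positive real constants. This statement also transfers to $\mathbb{F}$. Taking valuations gives the claim.
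\end{proof}

\appendix
\section{Example: Types $B_n$ and $C_n$}\label{app}

Let $G$ have type $C_n$, so that $G^\vee$ has type $B_n$. Their identity components are $\PSp(2n,\R)$ and $\SO_0(n,n+1)$. In both groups we write the Jordan projection as
\[
  (\lambda_1,\dots,\lambda_n),\qquad \lambda_1\geqslant\dots\geqslant\lambda_n\geqslant0,
\]
where the $e^{\lambda_k}$ are the $n$ largest moduli of eigenvalues in the standard representation.

The first $n-1$ simple roots of either group are $\lambda_k-\lambda_{k+1}$. The last simple root is $2\lambda_n$ for $G$ and $\lambda_n$ for $G^\vee$. With $d_1=\dots=d_{n-1}=1$ and $d_n=1/2$, the map $\psi$ is the identity in these coordinates. Theorem \ref{main} becomes
\[
  \big|\lambda_k(\rho^\vee(\gamma))-\lambda_k(\rho(\gamma))\big|\leqslant C\ell(\gamma),\qquad k=1,\dots,n,
\]
and Theorem \ref{boundary} becomes an equality of sets:
\[
  \partial\Hit(\PSp(2n,\R))=\partial\Hit(\SO(n,n+1)).
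\]
For $n=2$ the two groups are isomorphic, and the resulting symmetry of the boundary is
\[
  \iota(\lambda_1,\lambda_2)=\tfrac{1}{\sqrt2}\,(\lambda_1+\lambda_2,\ \lambda_1-\lambda_2).
\]

\end{document}
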